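\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\crk}{\mathrm{cr}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Cycle Rank is Fixed-Parameter Tractable\\ via Localization and Flow-Augmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a fixed-parameter algorithm for \emph{cycle rank}, the directed analogue of treedepth introduced by Eggan in 1963. It decides whether an $n$-vertex directed graph has cycle rank at most $k$ in deterministic time $2^{2^{O(k)}}n^{O(1)}$. This answers a question raised in 2012 by Gruber and by Giannopoulou, Hunter, and Thilikos. To our knowledge, the best previous bound on general directed graphs was $n^{O(k)}$. We also show that deleting a minimum-weight set of at most $r$ vertices to reach cycle rank at most $k$ is fixed-parameter tractable in $r+k$.

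The proof has two steps: localize unknown strongly connected sets in a shallow hierarchy, and then turn the cuts around them into min-cuts. Given an almost optimal decomposition, we show that an optimal one needs only $2^{O(k)}$ new components, and that a single cut in an auxiliary graph describes all of them.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{cycle rank} $\crk(G)$ of a directed graph $G$ is the number of rounds needed to make $G$ acyclic, when each round may delete one vertex from every strongly connected component (SCC). Formally, $\crk(G)=0$ if $G$ is acyclic. If $G$ is strongly connected and has an edge, then $\crk(G)=1+\min_v\crk(G-v)$. Otherwise, $\crk(G)$ is the maximum cycle rank of an SCC of $G$. Eggan~\cite{Egg63} introduced it to study the star height of regular languages. It also governs the least height of an elimination tree in sparse unsymmetric matrix factorization~\cite{EL05}, and the number of searchers in LIFO graph searching~\cite{GHT12}.

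Computing the cycle rank is NP-hard, and there is a polynomial-time $O(\log^{3/2}n)$-approximation~\cite{Gru12}. For constant $k$, following the definition decides whether $\crk(G)\le k$ in time $n^{k+O(1)}$. Gruber~\cite{Gru12} and Giannopoulou, Hunter, and Thilikos~\cite{GHT12} asked whether $k$ can be removed from the exponent:
\begin{center}
\emph{Can one decide whether $\crk(G)\le k$ in time $f(k)\cdot n^{O(1)}$?}
\end{center}

We show that the answer is yes, on all directed graphs.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an $n$-vertex directed graph $G$ and an integer $k$, decides whether $\crk(G)\le k$ in time $2^{2^{O(k)}}n^{O(1)}$.
\end{theorem}

On yes-instances, the algorithm also finds an optimal decomposition. The same method handles deletion to bounded cycle rank, even with weights.

\begin{theorem}\label{thm:deletion}
Let $G$ be a directed graph with nonnegative vertex weights, and let $r\ge1$ and $k\ge0$. In deterministic time $2^{(r+k+2)^{O(k+1)}}n^{O(1)}$, one can find a minimum-weight set $X$ with $|X|\le r$ and $\crk(G-X)\le k$, or report that none exists.
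\end{theorem}

The case $k=0$ is Directed Feedback Vertex Set. It was solved in~\cite{CLLOR08} without weights and in~\cite{KKPW25} with weights.

Theorem~\ref{thm:main} also applies to Eggan's original subject. By a theorem of McNaughton (see~\cite{Gru12}), the star height of a bideterministic language equals the cycle rank of its minimal trim deterministic automaton. Given this automaton, deciding whether the star height is at most $k$ is therefore fixed-parameter tractable, although it is NP-complete~\cite{Gru12}.

\paragraph{Cycle rank is not a bounded-size cut problem.}
A feedback vertex set of size $k$ is one small object. In contrast, a witness for cycle rank $2$ can already delete $\Omega(n)$ vertices. The usual step of pushing a cut to an important separator is also unsafe, because it moves vertices into a component whose rank may then increase.

\paragraph{The localization interface.}
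Our approach resembles the rooted flow-augmentation of Anand, Saranurak, and Wang~\cite{ASW26}, developed for strong connectivity oracles. They must capture a cut whose sink is unknown. The sink side is strongly connected, so they follow it down a shallow hierarchy of disjoint pieces until it contains the vertex designated for its piece. Flow-augmentation~\cite{KKPW25} then makes it a min-cut.

We localize all components of an unknown optimal decomposition at once. The hierarchy is an almost optimal decomposition, and the designated vertices are the ones it deletes. Localization then shows that only $2^{O(k)}$ components have to change (Lemma~\ref{lem:fresh}). We do not invoke the theorems of~\cite{ASW26}: our cuts need not be rooted minimal, and nested cuts must agree on the vertices they delete.

\paragraph{Our main subroutine: interval placement.}
We find the components that change by solving the following problem. An \emph{interval placement instance} consists of a directed graph $G=(V,E)$, a set $[N]$ of \emph{slots}, a list $L(v)\subseteq[N]$ for every vertex, and $q\ge1$ \emph{roles}. Role $j$ has a nonempty interval $I_j\subseteq[N]$ and a cost $w_j(v)\ge0$ for every vertex $v$. A \emph{placement} gives each vertex an interval $I(v)$ in one of two ways:
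\begin{itemize}
\item $v$ is \emph{ordinary}, and $I(v)=\{t\}$ for some $t\in L(v)$, at no cost; or
\item $v$ \emph{takes role $j$}, and $I(v)=I_j$, at cost $w_j(v)$.
\end{itemize}
Each role may be taken at most once, and we require
\begin{equation}\label{eq:edge}
\min I(u)\le\max I(v)\qquad\text{for every edge }(u,v)\in E.
\end{equation}

\begin{theorem}\label{thm:placement}
In deterministic time $2^{\poly(qN)}n^{O(1)}$, one can find a minimum-cost placement or report that no placement exists.
\end{theorem}

\paragraph{Roadmap.}
After an overview in Section~\ref{sec:overview} and notation in Section~\ref{sec:prelim}, we prove Theorem~\ref{thm:placement} in Section~\ref{sec:placement}. Section~\ref{sec:rank} develops the localization and derives Theorems~\ref{thm:main} and~\ref{thm:deletion}.

\paragraph{Undirected graphs.}
For a loopless graph with every edge present in both directions, the cycle rank is the treedepth minus one. Treedepth at most $k$ can be decided in time $2^{O(k^2)}n$~\cite{RRSS14}. That algorithm also improves an approximate decomposition, using dynamic programming over subtrees with no edges between them. In a directed graph, sibling subtrees can be joined by arbitrarily many edges, so they cannot be solved independently.

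\paragraph{More related work.}
Hatzel, Kwon, Lee, and Wiederrecht~\cite{HKLW25} describe the unavoidable butterfly minors of graphs with large cycle rank. We recall fixed-parameter algorithms of Kim, Kwon, and Lee for semi-complete digraphs and for bounded directed clique-width; we have not rechecked that reference and do not use it.

Section~\ref{sec:bundled} follows the algorithm of Kim, Kratsch, Pilipczuk, and Wahlstr\"om~\cite{KKPW25} for bundled cuts with pairwise linked edges. We need a version with one bundle per color, so we give a full proof. Encoding ordered lists by chains of implications appears in the work of Chitnis, Egri, and Marx~\cite{CEM17}. Our outer loop is iterative compression~\cite{RSV04}.

\section{Technical Overview}\label{sec:overview}

\paragraph{Cycle Rank.}
A decomposition is a forest of nested strongly connected sets, each with one deleted vertex, its \emph{pivot}. By adding vertices one at a time, we may assume that we have an old forest that is at most one level too high. Working bottom-up, we may also assume that we know the rank of every old node below the root. We write this rank as a label on the pivot of the node.

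Every strongly connected set $Q$ contains the pivot of the smallest old node that contains $Q$. This has two consequences. First, the rank of any vertex set is at most its largest label. So a bound on the rank can be certified one vertex at a time.

Second, the certificate is tight almost everywhere. Follow an optimal forest from the top, and stop at each node that is also an old node. Every node $Q$ visited before stopping is strictly smaller than the smallest old node containing it. That old node must therefore contain a vertex deleted above $Q$. This vertex and two level numbers identify $Q$, which leaves room for only $2^{O(k)}$ such nodes.

We guess how these nodes are nested and ordered. Their pivots become roles, and the gaps between their boundaries become slots. Any other vertex may use a slot if its label fits in the height that remains there. This is an interval placement instance.

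\paragraph{Interval Placement.}
We take one copy of $G$ for each slot $t$, which records the vertices that are forced to slot $t$ or later. Edges and lists become implications between these copies. A vertex that takes a role violates at most $N$ implications, its \emph{bundle}. A placement thus gives an ordinary cut with at most $qN$ edges.

Flow-augmentation turns a minimal part of this cut into a min-cut, which meets each flow path exactly once. It remains to ensure that the paths belonging to one role are cut at copies of the same vertex. After some impossible vertices are discarded, all these paths visit the candidates in the same order. One min-cut computation then fills all roles.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Graph Notions.}
A \emph{strong set} is a nonempty vertex set $Q$ such that $G[Q]$ is strongly connected; singletons are strong. Running times count arithmetic operations on weights as unit steps.

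\paragraph{Elimination Forests.}
An \emph{elimination forest} $\cF$ of $G$ is a rooted forest whose nodes are strong sets, each node $C$ having a \emph{pivot} $p_{\cF}(C)\in C$. The roots are the SCCs of $G$, and the children of $C$ are the SCCs of $G[C]-p_{\cF}(C)$. Roots have \emph{level} $1$, and the \emph{height} is the largest level. The following facts are immediate by induction on the level.
\begin{enumerate}
\item[(F1)] If two nodes intersect, one is an ancestor of the other. Every vertex is the pivot of exactly one node.
\item[(F2)] A node $C$ is an SCC of $G-S$, where $S$ consists of the pivots of the proper ancestors of $C$.
\end{enumerate}
We also use the following construction.
\begin{enumerate}
\item[(F3)] An elimination forest of $G-v$ yields one of $G$ with at most one more level. Add the SCC of $G$ containing $v$ as a root with pivot $v$, and make the previous roots inside it its children.
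\end{enumerate}

The \emph{depth} $\dep(G)$ is the least height of an elimination forest, and is $0$ for the empty graph. We abbreviate $\dep(G[U])$ by $\dep(U)$. Depth does not increase when passing to an induced subgraph (Lemma~\ref{lem:host} includes a proof). Comparing the two recursions gives $\dep(G)=\crk(G)+1$ for every nonempty loopless graph.

We assume from now on that $G$ is loopless. To justify this, form $G^\circ$ by replacing the loops at each vertex $v$ by a $2$-cycle through a new vertex $v^\circ$ of the same weight. Deleting $v$ from $G^\circ$ leaves $(G-v)^\circ$ and at most one isolated vertex. Deleting $v^\circ$ leaves a graph that contains $(G-v)^\circ$ as an induced subgraph. Hence deleting $v^\circ$ is never better than deleting $v$. By induction $\crk(G^\circ)=\crk(G)$, and the optimum in Theorem~\ref{thm:deletion} is preserved as well.

\paragraph{Cuts and Flow-Augmentation.}
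An \emph{$(s,z)$-cut} is an edge set that meets every path from $s$ to $z$. It is \emph{minimal} if no proper subset is an $(s,z)$-cut. We write $H+A$ for $H$ with the edges of $A$ added at infinite capacity. We use the deterministic form of flow-augmentation.

\begin{theorem}[\cite{KKPW25}]\label{thm:augment}
Given a directed multigraph $H$, vertices $s,z$, and an integer $K$, one can compute in deterministic time $2^{\poly(K)}|H|^{O(1)}$ a list of sets $A\subseteq V(H)\times V(H)$ with the following property. Every minimal $(s,z)$-cut of $H$ with at most $K$ edges is a minimum $(s,z)$-cut of $H+A$ for some $A$ in the list.
\end{theorem}

\paragraph{Color Coding.}
Composing a perfect hash family with all permutations of $[q]$ gives the following.

\begin{lemma}[\cite{NSS95}]\label{lem:color}
Given an $n$-element set $V$ and $q\ge1$, one can list in deterministic time $2^{\poly(q)}n^{O(1)}$ maps $\chi:V\to[q]$ such that every injective partial map from $V$ to $[q]$ extends to a listed map.
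\end{lemma}

\section{Interval Placement}\label{sec:placement}

We first solve a cut problem, and then encode placements as its solutions.

\subsection{Colorful Bundled Cuts}\label{sec:bundled}

A \emph{bundled instance} is a directed multigraph $H$ with terminals $s,z$, whose edges are \emph{hard} or \emph{soft}. The soft edges are partitioned into \emph{bundles} $B=(e_{B,1},\dots,e_{B,N})$. Each bundle has a color in $[q]$ and a nonnegative weight, and satisfies:
\begin{equation}\label{eq:link}
\text{for } t>t',\text{ a path of hard edges leads from the tail of } e_{B,t}\text{ to the tail of } e_{B,t'}.
\end{equation}
A \emph{solution} is a set of bundles with distinct colors whose union is an $(s,z)$-cut.

\begin{lemma}\label{lem:bundled}
In deterministic time $2^{\poly(qN)}|H|^{O(1)}$, one can find a minimum-weight solution or report that none exists.
\end{lemma}

\begin{proof}
If $s$ cannot reach $z$, return the empty set. Otherwise, we enumerate several guesses and return the lightest set produced. We show that every produced set is a solution, and that some guess produces an optimal one. For the second claim, fix an optimal solution $Y^*$ and a minimal cut $Z$ contained in its union. Then $|Z|\le K:=qN$.

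\medskip\noindent\emph{Step 1: augment.}
Replace every hard edge by $K+1$ parallel copies, apply Theorem~\ref{thm:augment}, and guess $A$ from the list. From now on, hard edges and edges of $A$ have infinite capacity, and soft edges have capacity $1$. Let $\lambda$ be the maximum flow value in $H+A$, and drop the guess if $\lambda>K$. Compute simple $(s,z)$-paths $P_1,\dots,P_\lambda$ in $H+A$, no two of which share a soft edge.

For the right guess, $Z$ is a cut of $H+A$ with $|Z|=\lambda$. So each $P_i$ has exactly one edge of $Z$, and these are all the edges of $Z$. Let $S^*$ be the set reachable from $s$ in $(H+A)-Z$. Then
\begin{equation}\label{eq:prefix}
\text{a vertex of $P_i$ lies in $S^*$ if and only if it comes before the edge of $Z$ on $P_i$.}
\end{equation}
Indeed, the earlier vertices are reached from $s$ without using $Z$, and the later ones reach $z$ without using $Z$.

\medskip\noindent\emph{Step 2: order the candidates.}
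Guess distinct pairs $(c_i,t_i)\in[q]\times[N]$ for $i\in[\lambda]$. There are at most $K^K$ choices. In the right guess, the edge of $Z$ on $P_i$ is $e_{B,t_i}$, where $B$ is the bundle of color $c_i$ in $Y^*$. Let $J_c=\{i:c_i=c\}$. Below we consider only colors $c$ with $J_c\ne\emptyset$.

A bundle $B$ of color $c$ is a \emph{candidate} if $e_{B,t_i}$ lies on $P_i$ for every $i\in J_c$. Each such path orders the candidates by the positions of these edges. We mark a candidate $B$ if there are a candidate $B'$ of the same color and indices $i,j\in J_c$ with $t_i>t_j$, such that $B'$ precedes $B$ on $P_i$ and follows $B$ on $P_j$. The unmarked candidates \emph{survive}.

If two candidates are ordered differently by two paths, this rule marks one of them. Hence all paths of $J_c$ order the survivors in the same way, say $B_c^1,\dots,B_c^{m_c}$. Drop the guess if some $m_c$ is $0$.

For the right guess, the bundle $B\in Y^*$ of color $c$ is a candidate. Suppose it is marked because of $B',i,j$. By \eqref{eq:prefix}, the tail of $e_{B',t_i}$ is in $S^*$ and the tail of $e_{B',t_j}$ is not. This contradicts \eqref{eq:link}, since no hard edge leaves $S^*$. So $B=B_c^{a_c}$ for some index $a_c$.

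\medskip\noindent\emph{Step 3: compute one min-cut.}
Call the edges $e_{B_c^a,t_i}$ with $i\in J_c$ and $a\in[m_c]$ \emph{active}. Build a graph $H'$ from $H+A$ by removing the active edges and giving every other edge infinite capacity. For each color $c$, let $y_{c,0}=s$ and $y_{c,m_c}=z$, and add new vertices $y_{c,1},\dots,y_{c,m_c-1}$. For each $a\in[m_c]$, add:
\begin{itemize}
\item the edge $(y_{c,a-1},y_{c,a})$, whose capacity is the weight of $B_c^a$;
\item the edge $(y_{c,a},y_{c,a-1})$, with infinite capacity;
\item for each active edge $(u,v)$ of $B_c^a$, the edges $(u,y_{c,a-1})$ and $(y_{c,a},v)$, with infinite capacity.
\end{itemize}
Compute a minimum $(s,z)$-cut of $H'$, with source side $S$. Drop the guess if its capacity is infinite.

Otherwise, for each $c$ there is exactly one $a$ with $y_{c,a-1}\in S$ and $y_{c,a}\notin S$. We produce the set of these bundles $B_c^a$. Its weight is the capacity of the cut. Every edge $(u,v)$ of $H$ leaving $S$ is active, say in $B_c^a$. The infinite edges then force $y_{c,a-1}\in S$ and $y_{c,a}\notin S$, so this bundle was chosen. Thus the produced set is a solution.

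Finally, for the right guess, consider $S^*\cup\{y_{c,a}:a<a_c\}$. Only edges of $Z$ leave $S^*$ in $H+A$, and they are active. By \eqref{eq:prefix}, an active edge of $B_c^a$ has its tail in $S^*$ exactly when $a\le a_c$, and its head in $S^*$ exactly when $a<a_c$. So no infinite edge of $H'$ leaves this set. The capacity leaving it is the total weight of the bundles $B_c^{a_c}$, which is at most the weight of $Y^*$.
\end{proof}

\subsection{Placements as Cuts}

\begin{proof}[Proof of Theorem~\ref{thm:placement}]
Try every coloring $\chi:V\to[q]$ from Lemma~\ref{lem:color}. A placement \emph{agrees} with $\chi$ if every vertex $v$ that takes a role takes role $\chi(v)$. Every placement agrees with some listed coloring.

Fix $\chi$. For a vertex $v$ with $I_{\chi(v)}=[a,b]$ and a slot $t$, define
\[
f_v(t)=\min\bigl(\{t'\in L(v):t'\ge t\}\cup\{N+1\}\bigr),
\qquad
g_v(t)=\begin{cases}\min\{f_v(t),a\}&\text{if }t\le b,\\ f_v(t)&\text{if }t>b.\end{cases}
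\]
If $I(v)$ must end at slot $t$ or later, these are its earliest possible starts, without and with access to the role.

The graph $H$ has vertices $s$, $z$, and $v_t^-,v_t^+$ for $v\in V$ and $t\in[N]$. We read $v_{N+1}^+$ as $z$. The hard edges are:
\begin{enumerate}
\item[(i)] $(s,v_1^-)$, and $(v_t^-,v_{t-1}^-)$ for $2\le t\le N$, for each vertex $v$;
\item[(ii)] $(u_t^+,v_t^-)$ for each edge $(u,v)\in E$ and each slot $t$;
\item[(iii)] $(v_t^-,v^+_{g_v(t)})$ for each vertex $v$ and each slot $t$.
\end{enumerate}
Each vertex $v$ has one bundle, of color $\chi(v)$ and weight $w_{\chi(v)}(v)$. Its $t$-th edge is $(v_t^-,v^+_{f_v(t)})$. Condition \eqref{eq:link} holds by (i).

\medskip\noindent\emph{From a placement to a solution.}
Given a placement that agrees with $\chi$, let
\[
S=\{s\}\cup\{v_t^-:t\le\max I(v)\}\cup\{v_t^+:t\le\min I(v)\}.
\]
No edge of type (i) leaves $S$, and by \eqref{eq:edge} no edge of type (ii) does. If $v$ is ordinary in slot $t'$, then $g_v(t)\le f_v(t)\le t'$ for all $t\le t'$. So neither its soft edges nor its edges of type (iii) leave $S$. If $v$ takes a role with interval $[a,b]$, then $g_v(t)\le a$ for all $t\le b$, so its edges of type (iii) do not leave $S$. Hence the bundles of the vertices taking roles form a solution. Its weight is the cost of the placement.

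\medskip\noindent\emph{From a solution to a placement.}
Delete the bundles of a solution, and let $S\not\ni z$ be the set reachable from $s$. For each $v$, let $\alpha_v$ be the largest $t$ with $v_t^-\in S$; it exists by (i). Write $I_{\chi(v)}=[a,b]$.
\begin{itemize}
\item If $v^+_{f_v(\alpha_v)}\in S$, then $f_v(\alpha_v)\in L(v)$. We make $v$ ordinary in this slot.
\item Otherwise, the bundle of $v$ was deleted. By (iii), $v^+_{g_v(\alpha_v)}\in S$, so $g_v(\alpha_v)\ne f_v(\alpha_v)$. This means that $\alpha_v\le b$ and $g_v(\alpha_v)=a$. We let $v$ take role $\chi(v)$.
\end{itemize}
In both cases, $v^+_{\min I(v)}\in S$ and $\alpha_v\le\max I(v)$. For an edge $(u,v)\in E$, the edges of type (ii) now give $\min I(u)\le\alpha_v\le\max I(v)$. Each role is taken at most once, since the deleted bundles have distinct colors. The cost is at most the weight of the solution.

It therefore suffices to apply Lemma~\ref{lem:bundled} for every $\chi$ and keep the cheapest placement.
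\end{proof}

\section{Cycle Rank Algorithm}\label{sec:rank}

Throughout this section, $\cO$ is a given elimination forest of $G$ of height at most $D$. We write
\[
\mu(D,d)=\min\{2^{D+2d},\,(D+1)^d\}.
\]

\subsection{Localization}

Every strong set $Q$ lies in a root of $\cO$. The \emph{host} $h(Q)$ is the deepest node of $\cO$ that contains $Q$. A \emph{labeling} is a map $\ell:V\to\mathbb{N}\cup\{\infty\}$ with $\ell(p_{\cO}(C))\ge\dep(C)$ for every node $C$ of $\cO$. It is \emph{exact at $C$} if equality holds.

\begin{lemma}\label{lem:host}
The following hold.
\begin{enumerate}
\item Every strong set $Q$ contains $p_{\cO}(h(Q))$.
\item For every $U\subseteq V$, an elimination forest of $G[U]$ of height at most $D$ can be computed in polynomial time. In particular, $\dep(U)\le\dep(G)$.
\item For every labeling $\ell$ and strong set $Q$, we have $\dep(Q)\le\max_{v\in Q}\ell(v)$.
\end{enumerate}
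\end{lemma}

\begin{proof}
If $Q$ avoided the pivot of its host, it would lie in a child of its host. This proves the first item.

For the second, build the forest from the top, and give each node $Q$ the pivot $p_{\cO}(h(Q))$. A child of $Q$ lies in $h(Q)$ and avoids this pivot, so its host is strictly deeper. Hence there are at most $D$ levels. Choosing $\cO$ to be optimal gives $\dep(U)\le\dep(G)$.

The third item follows from the first two, since $\dep(Q)\le\dep(h(Q))\le\ell(p_{\cO}(h(Q)))$.
\end{proof}

Now let $X\subseteq V$, and let $\cF$ be an elimination forest of $G-X$ of height at most $d$. A node of $\cF$ is \emph{old} if the same vertex set is a node of $\cO$. It is \emph{fresh} if neither it nor any of its ancestors is old.

\begin{lemma}\label{lem:fresh}
The forest $\cF$ has at most $|X|\cdot\mu(D,d)$ fresh nodes.
\end{lemma}

\begin{proof}
For a fresh node $Q$, let $i(Q)\in[d]$ be its level in $\cF$, and let $j(Q)\in[D]$ be the level of $h(Q)$ in $\cO$. These two numbers, together with any one vertex of $h(Q)$, determine $Q$. Indeed, by (F1), the vertex and $j(Q)$ determine $h(Q)$. Then $Q$ is the node of $\cF$ on level $i(Q)$ that contains $p_{\cO}(h(Q))$.

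Since $Q$ is not old, the strong set $h(Q)$ strictly contains $Q$. By (F2), $h(Q)$ contains a vertex of $X$ or the $\cF$-pivot of a proper ancestor of $Q$. We use this to give $Q$ a code, by induction on $i(Q)$.
\begin{itemize}
\item If $h(Q)$ meets $X$, fix a vertex $x$ in the intersection. The code of $Q$ is $x$ followed by the pair $(i(Q),j(Q))$.
\item Otherwise, let $Q'$ be the highest proper ancestor of $Q$ with $p_{\cF}(Q')\in h(Q)$. It is fresh. The code of $Q$ is the code of $Q'$ followed by $(i(Q),j(Q))$.
\end{itemize}
By induction, the code without its last pair identifies a vertex of $h(Q)$, namely $x$ or $p_{\cF}(Q')$. So the code determines $Q$.

It remains to count codes. In the second case, we have $i(Q')<i(Q)$. Moreover, $h(Q)$ meets $Q'$ and avoids both $X$ and the pivots of the proper ancestors of $Q'$. By (F2), $h(Q)\subseteq Q'\subseteq h(Q')$, and so $j(Q')\le j(Q)$.

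Thus, along a code, the first coordinates strictly increase and the second coordinates do not decrease. There are at most $2^d$ choices for the set of first coordinates. If this set has size $m\le d$, there are $\binom{D+m-1}{m}\le2^{D+d}$ choices for the second coordinates. The sequence of pairs is also a partial map from $[d]$ to $[D]$, and there are $(D+1)^d$ such maps. Hence each $x\in X$ starts at most $\mu(D,d)$ codes.
\end{proof}

\subsection{Compression}

Fix integers $r\ge1$ and $d\ge0$, vertex weights $w\ge0$, and a labeling $\ell$. Let $M=r\cdot\mu(D,d)$.

A \emph{pattern} is a sequence of $m\le M$ nonempty intervals in $[N]$, where $N=2m+1$, with two properties. Any two of its intervals are nested or disjoint, and the number $\cov(t)$ of intervals containing a slot $t$ is at most $d$. There are $2^{\poly(M)}$ patterns.

Each pattern defines an interval placement instance on $G$:
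\begin{itemize}
\item each of its $m$ intervals gives a \emph{pivot role} of cost zero;
\item there are $r$ \emph{deletion roles}, each with interval $[N]$ and cost function $w$;
\item the lists are $L(v)=\{t\in[N]:\cov(t)+\ell(v)\le d\}$.
\end{itemize}
The next two lemmas relate these instances to elimination forests.

\begin{lemma}\label{lem:sound}
Consider a placement for any pattern, and let $Y$ be the set of vertices that take deletion roles. Then $\dep(G-Y)\le d$.
\end{lemma}

\begin{proof}
For $U\subseteq V\setminus Y$, define the load of $U$ at slot $t$ as the sum of two terms. The first is the number of vertices of $U$ that take a role whose interval contains $t$. The second is the largest label of an ordinary vertex of $U$ in slot $t$, or $0$ if there is none. Let $\load(U)$ be the maximum over all slots. The pattern and the lists guarantee $\load(V\setminus Y)\le d$.

We prove $\dep(U)\le\load(U)$ by induction on $|U|$. The empty set is trivial. Load is monotone and depth is a maximum over SCCs, so we may assume that $U$ is strong.

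Any two intervals $I(v)$ with $v\in U$ are nested or disjoint. Let $I$ be the leftmost inclusion-maximal one. Every other interval lies inside $I$ or entirely to its right. By \eqref{eq:edge}, no edge goes from a vertex of the second kind to a vertex of the first kind. Since $U$ is strong, all the intervals lie inside $I$.

If every vertex of $U$ is ordinary, then $I$ is a single slot, and the claim is item~3 of Lemma~\ref{lem:host}. Otherwise, some vertex $v\in U$ takes a role and has $I(v)=I$. Indeed, if $|I|>1$ then only a role can have interval $I$, and if $|I|=1$ then all the intervals equal $I$. Removing $v$ lowers the load by one at each slot of $I$, and the load outside $I$ is zero. Therefore
\[
\dep(U)\le1+\dep(U\setminus\{v\})\le1+\load(U\setminus\{v\})=\load(U).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:complete}
Suppose that $|X|\le r$, that $\dep(G-X)\le d$, and that $\ell$ is exact at every node of $\cO$ disjoint from $X$. Then some pattern has a placement of cost $w(X)$.
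\end{lemma}

\begin{proof}
Let $\cF$ be an elimination forest of $G-X$ of height at most $d$. By Lemma~\ref{lem:fresh}, it has $m\le M$ fresh nodes.

We write $\cF$ as a word. List the roots in topological order, so that edges between them go from left to right. Write each old node in the list as a single letter. Write each fresh node as a pair of brackets, and between them recursively write its children, again in topological order. Every vertex of $G-X$ either lies in exactly one letter or is the pivot of exactly one fresh node.

The $2m$ brackets split the word into $N=2m+1$ stretches, some possibly empty. These are the slots. The interval of a fresh node consists of the slots between its brackets. Brackets are nested at most $d$ deep, so these intervals form a pattern.

Let the vertices of $X$ take distinct deletion roles. Let the pivot of each fresh node take the role of that node. Make each remaining vertex ordinary, in the slot of its letter. The cost is $w(X)$.

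We check \eqref{eq:edge} for an edge $(u,v)$. It holds whenever $I(u)$ and $I(v)$ intersect. This covers the cases where an endpoint is in $X$, where both lie in one letter, and where one is the pivot of a fresh node containing the other. In the remaining case, $u$ and $v$ lie in different members of one topologically ordered list. The member containing $u$ is written first, so \eqref{eq:edge} holds again.

Finally, we check the lists. Let $Q$ be a letter in slot $t$, on level $i$ of $\cF$. Then $\cov(t)=i-1$ and $\dep(Q)\le d-i+1$. Since $Q$ is a node of $\cO$, every $v\in Q$ is the $\cO$-pivot of a node $C\subseteq Q$. This node is disjoint from $X$, so
\[
\ell(v)=\dep(C)\le\dep(Q)\le d-\cov(t).
\]
Thus $t\in L(v)$.
\end{proof}

\begin{lemma}\label{lem:compress}
Given $G,\cO,\ell,w,r,d$, there is an algorithm with running time $2^{\poly(M)}n^{O(1)}$ that either fails or returns a set $Y$ with $|Y|\le r$ and $\dep(G-Y)\le d$. If some set $X$ satisfies the hypotheses of Lemma~\ref{lem:complete}, it returns such a set with $w(Y)\le w(X)$.
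\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:placement} to every pattern; here $q\le2M$ and $N\le2M+1$. Return the vertices that take deletion roles in the cheapest placement found, and fail if there is no placement. Correctness follows from Lemmas~\ref{lem:sound} and~\ref{lem:complete}.
\end{proof}

\subsection{Computing the Labels}

Lemma~\ref{lem:compress} needs exact labels only at nodes that avoid $X$. We can therefore use it to compute the labels themselves.

\begin{lemma}\label{lem:labels}
Given $G$, $\cO$, and $d\ge1$, the following can be done in time $2^{\poly(\mu(D,d))}n^{O(1)}$.
\begin{enumerate}
\item Compute a labeling that is exact at every node $C$ with $\dep(C)\le d$, and is $\infty$ at the pivots of all other nodes.
\item Decide whether $\dep(G)\le d$, and if so compute an elimination forest of minimum height.
\end{enumerate}
\end{lemma}

\begin{proof}
Process the nodes $C$ of $\cO$ from the leaves upward, and first set $\ell(p_{\cO}(C))=\infty$. If the pivot of a proper descendant has label $\infty$, then $\dep(C)>d$, and we are done with $C$. Otherwise, the labels are exact at all proper descendants.

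Run Lemma~\ref{lem:compress} on $G[C]$ and the subtree of $\cO$ rooted at $C$, with $r=1$, zero weights, and depth bound $d'=0,1,\dots,d-1$ in turn. A success at $d'$ implies $\dep(C)\le d'+1$. Conversely, suppose $d'=\dep(C)-1$, and let $X$ consist of the root pivot of an optimal forest of $G[C]$. Every node of the subtree that avoids $X$ is a proper descendant of $C$, so this run succeeds.

Hence all runs fail if $\dep(C)>d$. Otherwise, the first success is at $d'=\dep(C)-1$, and we set $\ell(p_{\cO}(C))=d'+1$. This proves the first item. The set returned by that run is nonempty, because $\dep(C)>d'$. So we also obtain an \emph{optimal pivot}, that is, a vertex $v$ with $\dep(C\setminus\{v\})=\dep(C)-1$.

The labels at the roots decide whether $\dep(G)\le d$. If so, we build a new forest from the top. For each new node $Q$, item~2 of Lemma~\ref{lem:host} gives a forest of $G[Q]$ of height at most $D$. Applying the above procedure to it gives an optimal pivot for $Q$. There are $n$ nodes in total.
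\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d=k+1$. Number the vertices $v_1,\dots,v_n$, and let $G_i=G[\{v_1,\dots,v_i\}]$. Starting from the empty graph, we maintain a minimum-height elimination forest of $G_i$, of height at most $d$.

By (F3), the forest of $G_{i-1}$ gives a forest $\cO$ of $G_i$ of height at most $D=d+1$. Apply item~2 of Lemma~\ref{lem:labels}. If $\dep(G_i)>d$, then $\crk(G)>k$, and we reject. Otherwise, we continue with the new forest, and we accept after $G_n$. Since $\mu(d+1,d)\le2^{3k+4}$, the total time is $2^{2^{O(k)}}n^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deletion}]
Let $d$ and $G_i$ be as above. Call $X$ \emph{feasible} for $G_i$ if $|X|\le r$ and $\dep(G_i-X)\le d$. Starting from $X_0=\emptyset$, we maintain a minimum-weight feasible set $X_i$.

Given $X_{i-1}$, use the preceding proof to compute a forest of $G_{i-1}-X_{i-1}$ of height at most $d$. Add the vertices of $X_{i-1}\cup\{v_i\}$ one by one using (F3). This gives a forest $\cO$ of $G_i$ of height at most $D=d+r+1$. Label it using item~1 of Lemma~\ref{lem:labels}.

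If $X$ is feasible for $G_i$, then every node of $\cO$ disjoint from $X$ has depth at most $d$, so the labeling is exact there. Thus Lemma~\ref{lem:compress} returns a minimum-weight feasible set whenever a feasible set exists. If it fails, then $G_i$ has no feasible set, and neither does $G$. The running time follows from $M\le r(r+k+3)^{k+1}$.
\end{proof}

\paragraph{Open Questions.}
The dependence on $k$ in Theorem~\ref{thm:main} is doubly exponential, because all fresh nodes go into one cut instance. Can it be reduced to $2^{\poly(k)}$, as for treedepth? Our method also leaves open the fixed-parameter tractability of directed pathwidth. There the intervals need not be nested or disjoint, and we have no analogue of Lemma~\ref{lem:fresh}.

\paragraph{AI Disclosure.}
This paper, including its proofs, was written by an AI model.

\end{document}
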